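\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\def\F{{\mathbb{F}}} \def\Q{{\mathbb{Q}}} \def\R{{\mathbb{R}}} \def\Z{{\mathbb{Z}}}
\def\cB{{\mathcal{B}}} \def\cP{{\mathcal{P}}}
\def\Creg{{\mathcal{C}_{\mathrm{reg}}}}
\def\cc{{\curvearrowright}}
\newcommand\Prob{\operatorname{Prob}}
\newcommand\Fin{\operatorname{Fin}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\supp{\operatorname{supp}}
\newcommand\bary{\operatorname{bar}}
\newcommand\PSL{\operatorname{PSL}}

\begin{document}
\title{Groups that are measure equivalent to a product of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
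\maketitle

\begin{abstract}
Let $\Gamma_1,\ldots,\Gamma_n$ be non-elementary hyperbolic groups or, more generally, acylindrically hyperbolic groups. We prove that a countable group is measure equivalent to $\Gamma_1\times\cdots\times\Gamma_n$ if and only if, up to finite index and finite kernel, it is a lattice in a product $G_1\times\cdots\times G_n$ of locally compact groups with $G_i$ measure equivalent to $\Gamma_i$. No mixing, irreducibility or integrability is assumed. For hyperbolic factors we also determine what replaces the Monod--Shalom superrigidity theorem when its mixing hypothesis is dropped, and we treat extensions with amenable kernel.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper describes the countable groups that are measure equivalent to a direct product of negatively curved groups, such as $\F_2\times\F_2$. We begin with the vocabulary needed to state the answer. Locally compact groups are second countable (lcsc), measure spaces are standard and $\sigma$-finite, and identities between measurable objects hold up to null sets.

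\begin{defn}[Measure equivalence]
Let $G,H$ be unimodular lcsc groups. A {\bf $(G,H)$-coupling} is a nonzero measure space $(\Omega,m)$ with commuting measure-preserving actions of $G$ and $H$ such that $\Omega\cong G\times Y$ as a $G$-space and $\Omega\cong H\times X$ as an $H$-space, where $X,Y$ have finite measure. If a coupling exists then $G$ and $H$ are {\bf measure equivalent}. This is an equivalence relation, it is compatible with direct products, and a lattice is measure equivalent to its ambient group \cite{BFS13}.
\end{defn}

\begin{defn}[Negatively curved groups]
An infinite countable group $H$ is a {\bf non-elementary convergence group} if it acts by homeomorphisms on a nonempty compact metrizable space $B$, properly on the space $B^{(3)}$ of distinct triples, and preserves no set of one or two points. Non-elementary hyperbolic and relatively hyperbolic groups are examples. A countable group $H$ belongs to the class {\bf $\Creg$} of Monod and Shalom if $H^2_b(H,\ell^2H)\ne0$. This class contains all acylindrically hyperbolic groups \cite{Ham08,HO13}.
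\end{defn}

\begin{defn}[Standing hypothesis]
We say $\Gamma$ is a {\bf negatively curved product} if $\Gamma=\Gamma_1\times\cdots\times\Gamma_n$ with $n\ge2$, and either every $\Gamma_i$ is a non-elementary convergence group or every $\Gamma_i$ is in $\Creg$. We write $N_i:=\prod_{j\ne i}\Gamma_j$.
\end{defn}

\begin{example}\label{ex:lattices}
The groups $\PSL_2(\Z[\sqrt2])$ and $\PSL_2(\Z[1/p])$ are lattices in $\PSL_2(\R)\times\PSL_2(\R)$ and $\PSL_2(\R)\times\PSL_2(\Q_p)$. The simple groups of Burger and Mozes \cite{BM00} are lattices in products of two tree automorphism groups. All of them are measure equivalent to $\F_2\times\F_2$, and none is virtually a product of two infinite groups.
\end{example}

\subsection{The measure equivalence class of a product}

Furman proved that a group measure equivalent to a lattice in a higher rank simple Lie group is, up to finite groups, another such lattice \cite{Fur99a}. Monod and Shalom studied the same problem for negatively curved products \cite{MS06}. They identified the unknown group $\Lambda$ when it is already given as such a product, and also when the coupling satisfies irreducibility and mild mixing conditions. These conditions rule out the groups of Example \ref{ex:lattices}. To our knowledge the measure equivalence class itself has had no description, even for $\F_2\times\F_2$. Our main result is that the construction in Example \ref{ex:lattices} accounts for the whole class.

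\begin{thm}\label{thm:main}
Let $\Gamma=\Gamma_1\times\cdots\times\Gamma_n$ be a negatively curved product and let $\Lambda$ be a countable group. The following are equivalent.
\begin{enumerate}
\item $\Lambda$ is measure equivalent to $\Gamma$.
\item There are a normal subgroup $\Lambda_0\le\Lambda$ of index at most $n!$, unimodular lcsc groups $G_i$ measure equivalent to $\Gamma_i$, and a homomorphism
$$\iota:\Lambda_0\to G_1\times\cdots\times G_n$$
with finite kernel, whose image is a lattice that projects densely to each $G_i$.
\end{enumerate}
If the $\Gamma_i$ are convergence groups then the $G_i$ can be chosen with trivial amenable radical.
\end{thm}

\begin{remark}
The groups $G_i$ are not known in advance; they are built from the coupling. In general they cannot be fixed once and for all, because the class of a single factor can be very large. The theorem reduces the problem for a product to the problem for its factors. It does not list the lcsc groups that are measure equivalent to $\F_2$.
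\end{remark}

\subsection{Orbit equivalence}

A probability-measure-preserving (pmp) action of a negatively curved product is {\bf irreducible} if each $N_i$ acts ergodically. Two pmp actions are {\bf virtually conjugate} if they are induced from actions of finite index subgroups that become conjugate after dividing by finite normal subgroups.

For torsion-free groups, Monod and Shalom showed that an action on which each $\Gamma_i$ is ergodic can be orbit equivalent to a {\em mildly mixing} action of another group only if the two are conjugate \cite{MS06}. The next theorem assumes nothing about the second action. It is the counterpart for products of Furman's dichotomy in higher rank \cite{Fur99b}.

\begin{thm}\label{thm:oe}
Let $\Gamma$ be a product of $n\ge 2$ non-elementary convergence groups $\Gamma_i$, and let $\Gamma\cc X$ be an essentially free irreducible pmp action. Suppose it is stably orbit equivalent to an essentially free ergodic pmp action $\Lambda\cc Y$. Then in Theorem \ref{thm:main} we can arrange that there are homomorphisms $\tau_i:\Gamma_i\to G_i$ with finite kernel and lattice image, and a $\Gamma$-equivariant measurable map
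$$X\to\iota(\Lambda_0)\backslash(G_1\times\cdots\times G_n),$$
where $\Gamma$ acts on the right through the $\tau_i$. Either every $G_i$ is discrete and the two actions are virtually conjugate, or the image measure is non-atomic.
\end{thm}

So an irreducible action is superrigid unless it has a non-atomic homogeneous quotient of this kind.

\subsection{Other results}

\subsubsection{Commensurated subgroups}
Theorem \ref{thm:main} has purely algebraic consequences for $\Lambda$.

\begin{cor}\label{cor:comm}
Suppose $\Lambda$ is measure equivalent to a product of $n\ge2$ non-elementary convergence groups. Then some finite index subgroup of $\Lambda$ either has an infinite commensurated subgroup of infinite index, or maps with finite kernel onto a lattice in a connected semisimple Lie group. If the factors are non-abelian free groups then this Lie group is $\PSL_2(\R)^n$.
\end{cor}

\subsubsection{Amenable normal subgroups}
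The same method applies to $\F_2\times\Z$ and to other extensions with amenable kernel.

\begin{thm}\label{thm:amenable}
Let $N$ be an amenable normal subgroup of a countable group $\Gamma$ such that $\Gamma/N$ is a non-elementary convergence group. Let $\Lambda$ be a countable group measure equivalent to $\Gamma$. Then there are a unimodular lcsc group $G$, measure equivalent to $\Gamma/N$ and with trivial amenable radical, and a homomorphism $\iota:\Lambda\to G$ with dense image such that $\iota^{-1}(K)$ is amenable for every compact subgroup $K\le G$.
\end{thm}

\subsubsection{Locally compact completions}
All of these results come from Theorem \ref{thm:completion}, which applies to any normal subgroup $N$ of any countable group $\Gamma$. Informally: if the self-couplings of $\Gamma$ preserve $N$, then every group measure equivalent to $\Gamma$ maps densely into a locally compact group that is measure equivalent to $\Gamma/N$.

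\subsection{Related literature}

Our starting point is Bowen's study of equivalence relations acting on hyperbolic bundles \cite{Bow15}, which builds on work of Adams \cite{Ada94} and Kaimanovich \cite{Kai04}. There, an invariant field of boundary measures is either supported on at most two points or has a barycenter. In the first case there is a canonical field, which normalizers must preserve. In the second case mass transport yields finiteness, and this is used as a contradiction. We use the same dichotomy but keep the second case. The barycenter gives invariant sets of finite measure, we treat these as kernels of integral operators, and the compactness of the operators produces the groups $G_i$.

The fact that a self-coupling of a negatively curved product matches up the factors (Proposition \ref{prop:split}) is essentially due to Monod and Shalom \cite{MS06}. We prove it in the form we need. What is new is the construction in \S\ref{sec:completion} and the lattice property in \S\ref{sec:lattices}.

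Studying an unknown group through the self-coupling $(\Omega\times\Omega)/\Lambda$ is Furman's idea \cite{Fur99a}. Its general form in \cite{BFS13} requires all self-couplings to map to one fixed group, which fails for free factors. Our replacement resembles the construction of isometric factors from invariant kernels \cite{GW16} and Shalom's use of continuous vectors for irreducible lattices \cite{Sha00}. In the quasi-isometric category, Margolis has used locally compact completions to study groups quasi-isometric to products of hyperbolic spaces \cite{Mar22}. Tensor decompositions of the von Neumann algebras of groups in our measure equivalence classes are classified in \cite{DHI19}.

\subsection{Organization}

Boundary fields are treated in \S\ref{sec:fields} and applied to self-couplings in \S\ref{sec:self}. Apart from its last subsection, \S\ref{sec:completion} uses no geometry. The results stated above are proven in \S\ref{sec:lattices}. Appendix \ref{sec:app} collects standard facts on measure-preserving actions, including the definition of finite covolume.

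\section{Fields of boundary measures}\label{sec:fields}

In this section $H$ is a non-elementary convergence group acting on $B$. Such a group contains an element of infinite order \cite{Tuk94}.

Since $H$ acts properly on $B^{(3)}$, there is a Borel function $a\ge0$ on $B^{(3)}$ with $\sum_ha(h^{-1}t)=1$ for all $t$. If the support of $\nu\in\Prob(B)$ has at least three points then $\nu^{\otimes3}(B^{(3)})>0$. In that case we define the {\bf barycenter} $\bary(\nu)\in\Prob(H)$ by
$$\bary(\nu)(h):=\frac{1}{\nu^{\otimes3}(B^{(3)})}\int_{B^{(3)}}a(h^{-1}t)\,d\nu^{\otimes3}(t).$$
This map is Borel and $H$-equivariant. It follows that $B$ carries no $H$-invariant probability measure: its barycenter would be an invariant probability measure on $H$, and a support of at most two points is excluded by definition.

Let $(Z,m)$ be an $H$-space of finite covolume. A {\bf field} on an $H$-invariant set $Z'\subset Z$ is an $H$-equivariant measurable map $\nu:Z'\to\Prob(B)$. The fields on $Z'$ form a weak* compact convex subset of the dual of $L^1(Z',C(B))$. This set is nonempty, since it contains $z\mapsto\sum_hb(h^{-1}z)h\nu_0$ for $b$ as in (\ref{eqn:b}) and any $\nu_0\in\Prob(B)$. An lcsc group acting on $Z'$ by measure-preserving maps commuting with $H$ acts on this set affinely and continuously. So {\em if the group is amenable, it has an invariant field.}

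Now let a countable group $L$ act on $Z$, preserving $m$ and commuting with $H$. For $C\le L$ let $\Fin(C)$ be the essential union of the $C$-invariant subsets of $Z$ of finite measure. It is invariant under $H$ and under the normalizer of $C$. The next two lemmas adapt the arguments of \cite{Bow15} to this setting.

\begin{lem}\label{lem:bary}
If $\nu$ is a $C$-invariant field on an $H\times C$-invariant set $Z'$, then $|\supp\nu(z)|\le2$ for a.e. $z\in Z'\setminus\Fin(C)$.
\end{lem}

\begin{proof}
Let $Z''$ be the set where the support has at least three points. Put $f(z)=\bary(\nu(z))(1)$ on $Z''$ and $f=0$ elsewhere. Then $f$ is $C$-invariant and $\sum_hf(hz)=1_{Z''}(z)$. By the mass transport formula (\ref{eqn:mtp}), $f$ is integrable. So the sets $\{f>1/k\}$ are $C$-invariant and have finite measure. Their $H$-translates cover $Z''$.
\end{proof}

\begin{lem}\label{lem:normalizer}
Suppose $C$ is normal in $L$ and $Z'\subset Z\setminus\Fin(C)$ is $H\times L$-invariant. If $Z'$ carries a $C$-invariant field then it carries an $L$-invariant field.
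\end{lem}

\begin{proof}
By Lemma \ref{lem:bary}, every $C$-invariant field on $Z'$ has supports of size at most two. Choose one, $\nu$, for which the set where the support has size two has the largest possible covolume. The supremum is attained by a countable convex combination.

Let $\eta$ be any other $C$-invariant field. Applying Lemma \ref{lem:bary} and maximality to $(\nu+\eta)/2$ shows that $\supp\eta(z)\subset\supp\nu(z)$ a.e. By normality this applies to $\eta=\nu\circ l^{\pm1}$ for each $l\in L$. Hence $z\mapsto\supp\nu(z)$ is $L$-invariant, and the uniform measure on this set is the required field.
\end{proof}

\begin{lem}\label{lem:nofield}
Let $\Omega$ be a coupling of countable groups $\Gamma$ and $\Lambda$, and let $\Gamma$ act on $B$ through a surjection $\Gamma\to H$. There is no $\Lambda$-invariant $\Gamma$-equivariant map to $\Prob(B)$ defined on a non-null $\Gamma\times\Lambda$-invariant subset $\Omega'\subset\Omega$.
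\end{lem}

\begin{proof}
The average of such a map over the finite measure space $\Omega'/\Lambda$ would be an $H$-invariant probability measure on $B$.
\end{proof}

\section{Self-couplings}\label{sec:self}

\subsection{Matching the factors}

Let $\Sigma$ be a coupling of a countable group $\Gamma$ with a second copy $\Gamma'$ of $\Gamma$. It need not be ergodic. For subgroups $C\le\Gamma$ and $C'\le\Gamma'$, let $F(C,C')$ be the essential union of the $C\times C'$-invariant sets $A\subset\Sigma$ with $m(A/C')<\infty$. Thus $F(C,C')$ is the preimage of $\Fin(C)\subset\Sigma/C'$. Define $F'(C,C')$ in the same way using the condition $m(A/C)<\infty$. Both sets are invariant under the normalizers of $C$ and $C'$.

\begin{prop}\label{prop:split}
If $\Gamma$ is a negatively curved product then there is a $\Gamma\times\Gamma'$-invariant measurable map $\pi:\Sigma\to\Sym(n)$ such that for all $i,k$,
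$$F(N_i,N_k')=F'(N_i,N_k')=\{\sigma\in\Sigma:~\pi(\sigma)(i)=k\}.$$
\end{prop}

\begin{proof}
\noindent{\bf Claim 1}. If $C\le\Gamma$ is infinite then $\bigcap_kF(C,N_k')$ is null.

\begin{proof}[Proof of Claim 1]
Otherwise there are $C\times N'_k$-invariant sets $A_k$ with $m(A_k/N_k')<\infty$ whose intersection $A$ is non-null. By (\ref{eqn:mtp}) applied to $\Sigma/N_k'$, for a.e. $\sigma$ only finitely many $\gamma\in\Gamma_k'$ satisfy $\gamma\sigma\in A_k$. So $c(\sigma):=|\{\gamma\in\Gamma':\gamma\sigma\in A\}|$ is finite a.e. This function is $C\times\Gamma'$-invariant. For large $t$ the set $A\cap\{c\le t\}$ is non-null, $C$-invariant and of measure at most $t\,m(\Sigma/\Gamma')$. This is impossible because the infinite group $C$ has a fundamental domain.
\end{proof}

\noindent{\bf Claim 2}. For each $k$, the set $\bigcup_iF(N_i,N_k')$ is conull.

\begin{proof}[Proof of Claim 2]
Suppose first that the factors are convergence groups. Choose infinite cyclic subgroups $C_i\le\Gamma_i$. Fix $i,k$ and apply \S\ref{sec:fields} with $H=\Gamma_k'$ and $Z=\Sigma/N_k'$.

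The set $S:=\Sigma\setminus F(C_i,N'_k)$ is invariant under $C_i\times N_i$ and $\Gamma'$. It carries a $C_i$-invariant field because $C_i$ is amenable. By Lemma \ref{lem:normalizer} with $L=C_i\times N_i$, it carries an $N_i$-invariant field. Since $N_i$ is normal in $\Gamma$, so does each translate $\gamma S$. By patching, so does $S_{ik}:=\Gamma S$. Lemma \ref{lem:normalizer} with $L=\Gamma$ now gives a $\Gamma$-invariant field on $S_{ik}\setminus F(N_i,N_k')$. By Lemma \ref{lem:nofield} this set is null, so
$$S_{ik}\subset F(N_i,N_k').$$

If $j\ne i$ then $C_i\le N_j$, so the $\Gamma$-invariant set $F(N_j,N_k')$ is contained in $F(C_i,N'_k)$ and misses $S_{ik}$. In particular $S_{ik}$ and $S_{jk}$ are disjoint. By Claim 1, for a.e. $\sigma$ and every $i$ there is a $k$ with $\sigma\in S_{ik}$. Different values of $i$ give different values of $k$, so every $k$ occurs. This proves the claim for convergence groups.

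Now suppose the factors are in $\Creg$. Here we follow \cite{MS06}. If $\Sigma_0:=\Sigma\setminus\bigcup_iF(N_i,N_k')$ is non-null then it is itself a coupling. We have $H_b^2(\Gamma',\ell^2\Gamma_k')\ne0$ because $\Gamma'$ retracts onto $\Gamma_k'$. Induction along a coupling is injective on second bounded cohomology with unitary coefficients \cite[\S4]{MS06}. So $H_b^2(\Gamma,V)\ne0$ for $V=L^2(\Sigma_0/N_k')$. The product formula $H_b^2(\Gamma,V)\cong\bigoplus_iH_b^2(\Gamma_i,V^{N_i})$ of \cite{BM02} shows that $V^{N_i}\ne0$ for some $i$. A superlevel set of an invariant vector contradicts the definition of $\Sigma_0$.
\end{proof}

Let $I_k(\sigma)=\{i:\sigma\in F(N_i,N_k')\}$, which is a.e. nonempty. Choose $i_k\in I_k(\sigma)$ for each $k$. If some index $j$ is never chosen then $\sigma\in\bigcap_kF(\Gamma_j,N_k')$, which is null by Claim 1. So for a.e. $\sigma$, every such choice is a bijection. This forces each $I_k(\sigma)$ to be a singleton, and defines a permutation $\pi(\sigma)$ with $F(N_i,N_k')=\{\pi(i)=k\}$.

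By symmetry, for a.e. $\sigma$ and each $k$ there is exactly one $j$ with $\sigma\in F'(N_j,N_k')$. So the next claim finishes the proof.

\medskip
\noindent{\bf Claim 3}. If $i\ne j$ then $F(N_i,N_k')\cap F'(N_j,N_k')$ is null.

\begin{proof}[Proof of Claim 3]
Let $A$ be $N_i\times N_k'$-invariant with $m(A/N_k')<\infty$, and let $A'$ be $N_j\times N_k'$-invariant with $m(A'/N_j)<\infty$. The infinite group $\Gamma_j\le N_i$ acts on the finite measure space $A/N_k'$. By Poincar\'e recurrence, for a.e. $\sigma\in A\cap A'$ there are infinitely many $\gamma\in\Gamma_j$ with $\gamma\sigma\in A'$. By (\ref{eqn:mtp}) applied to $\Sigma/N_j$, there are only finitely many. So $A\cap A'$ is null.
\end{proof}
\end{proof}

\begin{prop}\label{prop:amenable}
If $N\le\Gamma$ is normal and amenable and $\Gamma/N$ is a non-elementary convergence group, then $F(N,N')=F'(N,N')=\Sigma$.
\end{prop}

\begin{proof}
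The complement of $F(N,N')$ carries an $N$-invariant field by amenability, hence a $\Gamma$-invariant field by Lemma \ref{lem:normalizer}. It is null by Lemma \ref{lem:nofield}. The other equality is symmetric.
\end{proof}

\subsection{Links}

Let $\Omega$ be a coupling of countable groups $\Gamma$ and $\Lambda$, and let $X\subset\Omega$ be a fundamental domain for $\Lambda$. Then $\Sigma:=(\Omega\times\Omega)/\Lambda$ is a coupling of $\Gamma$, acting on the first coordinate, with $\Gamma'$, acting on the second.

\begin{defn}
Let $M,M'$ be normal subgroups of $\Gamma$, $Z=\Omega/M$ and $Z'=\Omega/M'$. For $E\subset Z\times Z'$ write $E_z=\{z':(z,z')\in E\}$ and $E^{z'}=\{z:(z,z')\in E\}$. We call $E$ a {\bf link} if it is measurable, invariant under the diagonal action of $\Lambda$, and there is a constant $c_E$ with $m(E_z)\le c_E$ and $m(E^{z'})\le c_E$ for a.e. $z,z'$. We say $Z\times Z'$ is {\bf covered by links} if countably many links have conull union.
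\end{defn}

\begin{lem}\label{lem:links}
The essential union of the links in $Z\times Z'$ corresponds to the subset $F(M,M')\cap F'(M,M')$ of $\Sigma$.
\end{lem}

\begin{proof}
The $M\times M'$-invariant sets $A\subset\Sigma$ correspond to the $\Lambda$-invariant sets $E\subset Z\times Z'$, and
$$m(A/M')=\int_Xm(E_{Mx})\,dm(x),\qquad m(A/M)=\int_Xm(E^{M'x})\,dm(x).$$
Both are finite if $E$ is a link. Conversely, if both are finite then $E$ is the union of the links $\{(z,z')\in E:m(E_z)\le t,\ m(E^{z'})\le t\}$, for $t=1,2,\ldots$
\end{proof}

\begin{prop}\label{prop:reduce}
Let $\Gamma$ be a negatively curved product and let $\Omega$ be an ergodic $(\Gamma,\Lambda)$-coupling. There are a normal subgroup $\Lambda_0\le\Lambda$ of index at most $n!$ and a $\Gamma\times\Lambda_0$-invariant set $\Omega_0\subset\Omega$ such that:
\begin{itemize}
\item $\Omega$ is the disjoint union of the sets $\lambda\Omega_0$ for $\lambda\in\Lambda/\Lambda_0$. In particular $\Omega_0$ is an ergodic $(\Gamma,\Lambda_0)$-coupling and $\Omega_0/\Lambda_0=\Omega/\Lambda$.
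\item For each $i$, the space $(\Omega_0/N_i)\times(\Omega_0/N_i)$ is covered by $\Lambda_0$-invariant links.
\end{itemize}
\end{prop}

\begin{proof}
Let $Y=\Omega/\Gamma$ and $Z_i=\Omega/N_i$. The map $\pi$ of Proposition \ref{prop:split} is a $\Lambda$-invariant function on $Y\times Y$. By Lemma \ref{lem:links}, the links in $Z_i\times Z_k$ cover exactly the set where $\pi(i)=k$.

Let $E\subset Z_i\times Z_k$ and $\tilde E\subset Z_k\times Z_l$ be links, and put $h(z,z'')=m(E_z\cap\tilde E^{z''})$. This function is $\Lambda$-invariant, and its integral in either variable is at most $c_Ec_{\tilde E}$. So $\{h>\epsilon\}$ is a link for every $\epsilon>0$. By Fubini's Theorem, $h(z,z'')>0$ for a.e. triple with $(z,z')\in E$ and $(z',z'')\in\tilde E$. Therefore
$$\pi(y,y'')=\pi(y',y'')\,\pi(y,y')\quad\textrm{for a.e. }(y,y',y'').$$

Fix a typical $y_0$ and put $\rho(y)=\pi(y_0,y)$. Then $\pi(y,y')=\rho(y')\rho(y)^{-1}$ a.e. Because $\pi$ is $\Lambda$-invariant, $\rho(y)^{-1}\rho(\lambda y)$ is a.e. equal to a constant $\chi(\lambda)$, and $\chi:\Lambda\to\Sym(n)$ is an anti-homomorphism. Let $\Lambda_0$ be its kernel and let $\Omega_0$ be the preimage of a non-null level set of $\rho$. The translates of $\Omega_0$ by distinct cosets are disjoint, and they cover $\Omega$ by ergodicity. On $\Omega_0\times\Omega_0$ the permutation $\pi$ is the identity, which gives the second item.
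\end{proof}

\section{Locally compact completions}\label{sec:completion}

Throughout this section $\Omega$ is an ergodic coupling of countable groups $\Gamma$ and $\Lambda$, and $X\subset\Omega$ is a fundamental domain for $\Lambda$. We fix a normal subgroup $N\le\Gamma$ and put $H=\Gamma/N$ and $Z=\Omega/N$. Then $H$ and $\Lambda$ act on $Z$, and $H$ has a fundamental domain of finite measure.

\begin{defn}
A set $U\subset\Lambda$ is {\bf bounded} if there are sets $A,A'\subset Z$ of finite measure with $\inf_{\lambda\in U}m(\lambda A\cap A')>0$. Inverses and translates of bounded sets are bounded.
\end{defn}

If an lcsc group $G$ acts on $W$ and $f\ge0$ is Borel, we write $f^\natural(w):=\int_Gf(gw)\,dg$, where $dg$ is a right Haar measure. This function is $G$-invariant.

\begin{thm}\label{thm:completion}
Suppose $Z\times Z$ is covered by links. Then there are a unimodular lcsc group $G$, a homomorphism $\iota:\Lambda\to G$ with dense image, a measure-preserving action of $G\times H$ on a space $(W,m)$, and a measure-preserving $\Lambda\times H$-equivariant map $p:Z\to W$ with the following properties. (We also write $p$ for the composition $\Omega\to Z\to W$.)
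\begin{enumerate}
\item[(a)] A set $U\subset\Lambda$ is bounded if and only if $\iota(U)$ is relatively compact.
\item[(b)] $W$ has finite $H$-covolume.
\item[(c)] There is a constant $0<c<\infty$ such that $\int_Xf^\natural\circ p\,dm=c\int_Wf\,dm$ for every Borel $f\ge0$ on $W$.
\item[(d)] $G$ is measure equivalent to $H$.
\end{enumerate}
If $H$ is a non-elementary convergence group then we can also arrange:
\begin{enumerate}
\item[(e)] $G$ has trivial amenable radical and acts essentially freely on $W$.
\end{enumerate}
\end{thm}

\subsection{Proof sketch}

Suppose $\Lambda$ and $\Gamma_1\times\Gamma_2$ are lattices in $G_1\times G_2=\Omega$, and $N=\Gamma_2$. Then $Z=G_1\times(G_2/\Gamma_2)$, and we want to recover the factor $W=G_1$. Functions on $G_1$ have relatively compact orbits under the bounded subsets of $\Lambda$. In general we {\em define} $L^2(W)$ to be the space of all functions with this property. Links supply enough of them, because a link is the kernel of an operator that commutes with $\Lambda$ and is Hilbert--Schmidt on sets of finite measure. The group $G$ is the closure of $\Lambda$ acting on $L^2(W)$.

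\subsection{Bounded sets}

The first lemma is a zero-one law. Elements that keep a definite amount of mass from escaping to infinity let almost no mass escape.

\begin{lem}\label{lem:tight}
Let $U\subset\Lambda$ be bounded, let $D\subset Z$ have finite measure and let $\epsilon>0$. There is a set $D'\subset Z$ of finite measure such that $m(\lambda D\setminus D')<\epsilon$ for all $\lambda\in U$.
\end{lem}

\begin{proof}
Choose $A,A'$ of finite measure and $\delta>0$ with $m(\lambda A\cap A')\ge\delta$ for $\lambda\in U$. Finite unions of links are links. So there is a link $E$ with
$$(m\times m)\big((A\times D)\setminus E\big)<\epsilon\delta/2.$$
By Markov's inequality, the set $D_0:=\{z\in D:m(A\setminus E^z)\le\delta/2\}$ satisfies $m(D\setminus D_0)<\epsilon$.

Put $u(z)=m(A'\cap E^z)$. Then $\int u\,dm\le c_Em(A')$, so $D':=\{u\ge\delta/2\}$ has finite measure. Since $E$ is $\Lambda$-invariant, for $\lambda\in U$ and a.e. $z\in D_0$ we have
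$$u(\lambda z)=m(\lambda^{-1}A'\cap E^z)\ge m(\lambda^{-1}A'\cap A)-m(A\setminus E^z)\ge\delta/2.$$
Thus $\lambda D_0\subset D'$.
\end{proof}

Let $\cP$ be the set of $f\in L^2(Z)$ (real-valued) such that $\{\lambda f:\lambda\in U\}$ is relatively compact for every bounded $U$. This is a closed subspace, invariant under $\Lambda$ and $H$.

\begin{lem}\label{lem:kernel}
If $E$ is a link and $D\subset Z$ has finite measure, then the function $z\mapsto m(E_z\cap D)$ belongs to $\cP$.
\end{lem}

\begin{proof}
Let $Tf(z)=\int_{E_z}f\,dm$. The operator $T$ commutes with $\Lambda$, and $\|T\|\le c_E$ on $L^2(Z)$ by the Schur test. We must show $T1_D\in\cP$.

Given a bounded set $U$ and $\epsilon>0$, let $D'$ be as in Lemma \ref{lem:tight}. The restriction of $T$ to $L^2(D')$ is Hilbert--Schmidt, because $E\cap(Z\times D')$ has measure at most $c_Em(D')$. So $\{T1_{\lambda D\cap D'}:\lambda\in U\}$ is relatively compact. For $\lambda\in U$,
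$$\|\lambda T1_D-T1_{\lambda D\cap D'}\|_2=\|T1_{\lambda D\setminus D'}\|_2\le c_E\sqrt\epsilon.$$
As $\epsilon$ is arbitrary, $\{\lambda T1_D:\lambda\in U\}$ is totally bounded.
\end{proof}

\begin{lem}\label{lem:factor}
There is a $\Lambda\times H$-invariant sub-$\sigma$-algebra $\cB$ on which $m$ is $\sigma$-finite and such that $\cP=L^2(Z,\cB)$.
\end{lem}

\begin{proof}
If $f\in\cP$ and $\varphi:\R\to\R$ is Lipschitz with $\varphi(0)=0$, then $\varphi\circ f\in\cP$. So the sets $A$ with $1_A\in\cP$ form a ring. This ring contains $\{f>t\}$ for all $f\in\cP$ and $t>0$, since the indicator of that set is the $L^2$-limit of $\min(1,k(f-t)_+)$ as $k\to\infty$. Hence these indicators span a dense subspace of $\cP$. Because links cover $Z\times Z$, Lemma \ref{lem:kernel} shows that countably many members of the ring cover $Z$. Let $\cB$ be the $\sigma$-algebra they all generate.
\end{proof}

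\subsection{The group $G$}

Let $p:Z\to W$ be the factor map corresponding to $\cB$, so that $L^2(W)=\cP$. Let $G$ be the closure of the image of $\Lambda$ in the orthogonal group of $\cP$, with the strong operator topology, and let $\iota:\Lambda\to G$ be the natural map. Then $G$ is a Polish group. It commutes with $H$. It permutes the indicator functions, since these form a closed subset of $L^2(W)$. So it acts by automorphisms of the measure algebra of $W$.

\begin{lem}\label{lem:lc}
The group $G$ is locally compact and (a) holds.
\end{lem}

\begin{proof}
Let $U$ be bounded. Then $U^{-1}$ is bounded too. By a diagonal argument, any sequence in $U$ has a subsequence $\lambda_k$ such that both $\lambda_k$ and $\lambda_k^{-1}$ converge strongly on $\cP$. The two limits are mutually inverse isometries. So $\iota(U)$ is relatively compact in $G$.

Let $A\subset W$ have finite positive measure. The set
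\begin{equation}\label{eqn:O}
O_A:=\{g\in G:~m(gA\cap A)>m(A)/2\}
\end{equation}
is an open neighborhood of the identity. Its preimage in $\Lambda$ is bounded, and $\iota(\Lambda)\cap O_A$ is dense in $O_A$. So $O_A$ is relatively compact and $G$ is locally compact.

Finally, suppose $\iota(U)$ is relatively compact. Then $\{1_{\lambda A}:\lambda\in U\}$ is totally bounded in $L^1$. The union $A'$ of the sets in a finite $m(A)/2$-net satisfies $m(\lambda A\cap A')\ge m(A)/2$ for all $\lambda\in U$. So $U$ is bounded.
\end{proof}

By Mackey's point realization theorem \cite{Mac62}, we may now assume that $G\times H$ acts on $W$ by a Borel action.

To prove (b), choose an integrable $f>0$ on $W$. Formula (\ref{eqn:mtp}) on $Z$ shows that $\sum_hf(hw)$ is finite a.e. The function $b:=f/\sum_hf\circ h$ satisfies $\sum_hb(hw)=1$. By (\ref{eqn:mtp}) again, $\int_Wb\,dm=m(\Omega/\Gamma)<\infty$.

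\subsection{Integrating over orbits}

\begin{lem}\label{lem:wander}
The space $W$ is covered by countably many sets $A$ of finite measure such that $1_A^\natural$ is essentially bounded.
\end{lem}

\begin{proof}
For a link $E$ define $\Phi:Z\to L^2(Z)$ by $\Phi(z)=1_{E_z}$. This map is $\Lambda$-equivariant. It is $\cB$-measurable, because $\langle\Phi(z),1_D\rangle=m(E_z\cap D)$ is $\cB$-measurable for each $D$ by Lemma \ref{lem:kernel}. For nonzero $v\in L^2(Z)$, let $A$ be any $\cB$-measurable set of finite measure contained in
$$\{z:~\|\Phi(z)-v\|_2<\|v\|_2/4\}.$$
As $E$ and $v$ vary, countably many such sets cover $Z$. We regard them as subsets of $W$.

If $m(\lambda A\cap A)>0$ then $\|\lambda v-v\|_2\le\|v\|_2/2$, so $\langle\lambda v,v\rangle\ge\|v\|_2^2/2$. The set of $\lambda$ satisfying the last inequality is bounded, as one sees by approximating $v$ by a bounded function supported on a set of finite measure. The condition $m(gA\cap A)>0$ is open in $g$. So by (a) there is a compact set $K\subset G$ with $m(gA\cap A)=0$ for $g^{-1}\notin K$.

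By Fubini's Theorem, $1_A^\natural\le|K|$ a.e. on $A$, where $|K|$ is the Haar measure of $K$. The $G$-invariant set $S:=\{1_A^\natural>|K|\}$ therefore meets $A$ in a null set, so $1_{A\cap S}^\natural=0$ a.e. But $1_{A\cap S}^\natural=1_A^\natural>0$ on $S$. Hence $S$ is null.
\end{proof}

\begin{lem}\label{lem:unimodular}
The group $G$ is unimodular and (c), (d) hold.
\end{lem}

\begin{proof}
For Borel $f\ge0$ the function $f^\natural\circ p$ on $\Omega$ is $\Lambda$-invariant. So
$$m'(f):=\int_Xf^\natural\circ p\,dm$$
defines a measure $m'$ on $W$ that does not depend on $X$. It is nonzero and absolutely continuous with respect to $m$, by Fubini's Theorem. It is $\sigma$-finite by Lemma \ref{lem:wander}. It is $H$-invariant because $\Gamma$ preserves the measure on $\Omega/\Lambda$.

There is a continuous character $\Delta:G\to\R_{>0}$, trivial exactly when $G$ is unimodular, such that $(f\circ g)^\natural=\Delta(g)f^\natural$. So the density $r=dm'/dm$ is $H$-invariant and satisfies $r(g^{-1}w)=\Delta(g)r(w)$. Now $r\circ p$ is a finite, not a.e. zero function on the finite measure space $\Omega/\Gamma$, on which $\Lambda$ acts ergodically. Its distribution is invariant under multiplication by $\Delta(\iota(\lambda))$ for every $\lambda$. Hence $\Delta$ is trivial on $\iota(\Lambda)$, and so on $G$. By ergodicity $r$ is a constant $c$. This proves (c).

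If $f>0$ is integrable then (c) shows that $f^\natural<\infty$ a.e. The function $f/f^\natural$ is positive, has orbit integral $1$, and has integral $m(X)/c$. By (b) there is a function with the same properties for $H$. Let $S$ be an essentially free pmp $G\times H$-space, which exists by \cite{AEG94}. Lemma \ref{lem:transversal}, applied to each of the two groups, shows that $W\times S$ is a $(G,H)$-coupling.
\end{proof}

\subsection{The amenable radical}

It remains to arrange (e). Assume $H$ is a non-elementary convergence group and let $R$ be the amenable radical of $G$.

\medskip
\noindent{\bf Claim}. $R$ is compact.

\begin{proof}
Suppose not. Choose a countable dense subgroup $L\le G$ that contains $\iota(\Lambda)$ and such that $C:=L\cap R$ is dense in $R$. We apply \S\ref{sec:fields} to the $H$-space $W$. A $C$-invariant set $A$ of finite positive measure would give $R\subset O_A$, but the set $O_A$ of (\ref{eqn:O}) is relatively compact. So $\Fin(C)$ is null. Since $R$ is amenable, there is a $C$-invariant field on $W$. By Lemma \ref{lem:normalizer} there is an $L$-invariant field $\nu$. Then $\nu\circ p$ contradicts Lemma \ref{lem:nofield}.
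\end{proof}

Replace $G$ by $G/R$ and $W$ by $W/R$. Because $R$ is compact, (a)--(c) still hold, and so does (d) by the same proof. The amenable radical is now trivial.

Let $f>0$ be integrable. For a.e. $w$ the positive function $g\mapsto f(gw)$ is integrable and right-invariant under the stabilizer $G_w$, so $G_w$ is compact. The map $w\mapsto G_w$ is $H$-invariant and $G$-equivariant. It pushes the finite measure on $W/H$ forward to a conjugation-invariant finite measure on the compact subgroups of $G$. An amenable invariant random subgroup of an lcsc group lies in the amenable radical \cite{BDL16}. So $G_w$ is trivial a.e. This completes the proof of Theorem \ref{thm:completion}.

\section{Lattices}\label{sec:lattices}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Item 2 implies item 1 by the basic properties of measure equivalence. So let $\Omega$ be a $(\Gamma,\Lambda)$-coupling. We may assume it is ergodic \cite{Fur99a}. By Proposition \ref{prop:reduce} we may replace $(\Omega,\Lambda)$ with $(\Omega_0,\Lambda_0)$. Theorem \ref{thm:completion} then applies to each $N_i$ and gives $G_i$, $\iota_i$, $W_i$, $p_i$ and $c_i$. Put
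$$G=\prod_iG_i,\qquad\iota=(\iota_i)_i:\Lambda\to G,\qquad p=(p_i)_i:\Omega\to\prod_iW_i.$$
Let $X,Y\subset\Omega$ be fundamental domains for $\Lambda$ and $\Gamma$, and normalize so that $m(X)=1$. We must show that $\iota$ has finite kernel and that its image is a lattice.

\medskip
\noindent{\bf Claim 1}. If $\iota(U)$ is relatively compact then $U$ is finite.

\begin{proof}[Proof of Claim 1]
By (a), $U$ is bounded with respect to each $Z_i=\Omega/N_i$. Apply Lemma \ref{lem:tight} to the image of $Y$ in $Z_i$, which is a fundamental domain for $\Gamma_i$. We get finite sets $P_i\subset\Gamma_i$ such that
$$m(\lambda Y\setminus P_iN_iY)<\frac{m(Y)}{2n}\quad\textrm{for all }\lambda\in U.$$
The intersection of the sets $P_iN_iY$ is $PY$, where $P=\prod_iP_i$ is finite. So $m(\lambda Y\cap PY)\ge m(Y)/2$ for $\lambda\in U$. Since $\Lambda$ has a fundamental domain, $m(\lambda Y\cap PY)\to0$ as $\lambda\to\infty$. Thus $U$ is finite.
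\end{proof}

So $\ker\iota$ is finite and $\iota(\Lambda)$ is discrete.

\medskip
\noindent{\bf Claim 2}. If $h_i\ge0$ is an integrable $N_i$-invariant function on $\Omega/\Lambda$ for each $i$, then $\int\prod_ih_i=\prod_i\int h_i$.

\begin{proof}[Proof of Claim 2]
The conditional expectation of $h_1$ on the $\Gamma_1$-invariant sets is invariant under both $\Gamma_1$ and $N_1$. It is constant because $\Gamma$ acts ergodically. Since $h_2\cdots h_n$ is $\Gamma_1$-invariant, $\int\prod_ih_i=\int h_1\cdot\int h_2\cdots h_n$. Now repeat with $h_2,h_3,\ldots$
\end{proof}

By (b) there are integrable functions $b_i\ge0$ on $W_i$ with $\sum_{\gamma\in\Gamma_i}b_i\circ\gamma=1$ a.e. Put $b(w)=\prod_ib_i(w_i)$. We compute
$$I:=\int_G\int_Xb(g\,p(x))\,dm(x)\,dg$$
in two ways. Integrating over $G$ first, Claim 2 and (c) give
$$I=\int_X\prod_ib_i^\natural(p_i(x))\,dm(x)=\prod_ic_i\int_{W_i}b_i\,dm<\infty.$$

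On the other hand, fix $g\in G$. Each $p_i$ pulls null sets back to null sets, so $\sum_{\gamma\in\Gamma}b(g\,p(\gamma\omega))=1$ for a.e. $\omega$. Hence $\int_\Omega b(g\,p(\omega))\,dm(\omega)=m(Y)$. Let $D\subset G$ be a Borel fundamental domain for the right action of $\iota(\Lambda)$. Then
$$I=\frac1{|\ker\iota|}\int_D\sum_{\lambda\in\Lambda}\int_Xb(g\,p(\lambda x))\,dm(x)\,dg=\frac{m(Y)}{|\ker\iota|}\,|D|.$$
So $D$ has finite Haar measure and $\iota(\Lambda)$ is a lattice. The remaining assertions are part of Theorem \ref{thm:completion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:oe}]
The stable orbit equivalence gives an ergodic coupling $\Omega$ with $\Omega/\Lambda\cong X$ as a $\Gamma$-space and $\Omega/\Gamma\cong Y$ as a $\Lambda$-space \cite{Fur99b}. We run the previous proof, including item (e), and recall that $\Omega_0/\Lambda_0\cong X$.

A $G_i$-invariant function on $W_i$ pulls back to an $N_i$-invariant function on $X$, which is constant by irreducibility. By (e) and Lemma \ref{lem:transversal}, we may therefore identify $W_i$ with $G_i$, acting on itself by left translations. The group $\Gamma_i$ commutes with these translations. So it acts by $w\mapsto w\tau_i(\gamma)^{-1}$ for a homomorphism $\tau_i:\Gamma_i\to G_i$. By (b), $\tau_i$ has finite kernel and its image is a lattice. With $\tau=\prod_i\tau_i$, the map $p:\Omega_0\to G$ satisfies
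$$p(\gamma\lambda\omega)=\iota(\lambda)\,p(\omega)\,\tau(\gamma)^{-1}.$$
It descends to the required map $X\to\iota(\Lambda_0)\backslash G$. If some $G_i$ is not discrete then every fiber of $p_i$ is null, so the image measure has no atoms.

Suppose $G$ is discrete. After translating $p$ and conjugating $\tau$, we may assume $\Omega_1:=p^{-1}(1)$ is non-null. The group $\Theta:=\iota(\Lambda_0)\cap\tau(\Gamma)$ has finite index in $G$. The image of $\Omega_1$ in $X$ is $\Omega_1/\ker\iota$. It is invariant under $\tau^{-1}(\Theta)$ and is moved off itself by every other element of $\Gamma$. By ergodicity, $\Gamma\cc X$ is induced from it. In the same way $\Lambda\cc Y$ is induced from the action of $\iota^{-1}(\Theta)$ on $\Omega_1/\ker\tau$. After dividing by $\ker\tau$ and $\ker\iota$ respectively, both become the action of $\Theta$ on $\Omega_1/(\ker\iota\times\ker\tau)$.
\end{proof}

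\begin{proof}[Proof of Corollary \ref{cor:comm}]
Take $\Lambda_0$ and $G_i$ as in Theorem \ref{thm:main}, with trivial amenable radicals. Each $G_i$ is non-compact, being measure equivalent to an infinite group. Let $G_i^\circ$ denote its identity component.

Suppose some $G_i/G_i^\circ$ is non-compact. Let $O\le G_i$ be the preimage of a compact open subgroup of $G_i/G_i^\circ$. Then $O$ is open, commensurated and of infinite index. So $\iota_i^{-1}(O)$ is commensurated in $\Lambda_0$, and it has infinite index by density. It is infinite because it maps onto a lattice in the non-compact group $O\times\prod_{j\ne i}G_j$.

Otherwise every $G_i$ is almost connected. Having trivial amenable radical, it is a Lie group with finitely many components by the Gleason--Yamabe Theorem, and $G_i^\circ$ is semisimple with trivial center and no compact factors. This gives the second alternative.

Finally suppose $\Gamma_i$ is free and $G_i$ is almost connected. A cocompact lattice in $G_i^\circ$ is measure equivalent to $\Gamma_i$, so its first $\ell^2$-Betti number is positive \cite{Gab02}. The $L^2$-Betti numbers of a symmetric space of non-compact type vanish outside the middle dimension \cite{Bor85}. So $G_i^\circ=\PSL_2(\R)$.
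\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:amenable}]
Let $\Omega$ be an ergodic coupling. By Proposition \ref{prop:amenable} and Lemma \ref{lem:links}, Theorem \ref{thm:completion} applies to $N$. It remains to show that $\Lambda_1:=\iota^{-1}(K)$ is amenable when $K\le G$ is a compact subgroup.

Averaging a positive integrable function over $K$ and taking a superlevel set, we find a $K$-invariant subset of $W$ of finite positive measure. Its preimage $\Omega_1\subset\Omega$ is $\Lambda_1\times N$-invariant, and $N$ has a fundamental domain $D\subset\Omega_1$ of finite measure. If $Q_k\subset N$ are right F{\o}lner sets, then the normalized indicator functions of the sets $Q_kD$ are almost invariant under $\Lambda_1$. Since $L^2(\Omega_1)$ is a multiple of the regular representation of $\Lambda_1$, this group is amenable.
\end{proof}

\appendix

\section{Measure-preserving actions}\label{sec:app}

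A measure-preserving action of a countable group $H$ on $(Z,m)$ has {\bf finite covolume} if there is an integrable function $b\ge0$ with
\begin{equation}\label{eqn:b}
\sum_{h\in H}b(hz)=1\quad\textrm{for a.e. }z.
\end{equation}
The indicator of a fundamental domain of finite measure is an example. Multiplying by (\ref{eqn:b}) and changing variables gives the {\bf mass transport formula}: for measurable $f\ge0$,
\begin{equation}\label{eqn:mtp}
\int_Zf\,dm=\int_Zb(z)\sum_{h\in H}f(hz)\,dm(z).
\end{equation}
In particular, if $f$ is integrable then $\sum_hf(hz)$ is finite a.e. The {\bf covolume} of an $H$-invariant set $A$ is $\int_Ab\,dm$. By (\ref{eqn:mtp}) it does not depend on $b$. So it defines a finite measure on $Z/H$, which is preserved by every measure-preserving transformation that commutes with $H$.

\begin{lem}\label{lem:transversal}
Let a unimodular lcsc group $G$ act essentially freely on $(W,m)$, preserving $m$. Suppose there is an integrable $b>0$ with $b^\natural=1$ a.e. Then $W\cong G\times D$ as a measured $G$-space, where $D$ has finite measure.
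\end{lem}

\begin{proof}
We may assume that the action is free and that $b^\natural=1$ everywhere. By \cite{Kec92} there are a Borel set $S\subset W$ meeting every orbit and a compact neighborhood $V$ of the identity such that the sets $Vs$, for $s\in S$, are pairwise disjoint. Along each orbit the numbers $\int_Vb(gs)\,dg$ are positive and have sum at most $1$. So their maximum is attained at finitely many points. Taking the least of these in a fixed Borel order on $W$ gives a Borel set $D$ that meets each orbit exactly once.

The map $G\times D\to W$ is a Borel bijection. A $\sigma$-finite $G$-invariant measure on $G\times D$ is the product of Haar measure with a measure $\mu$ on $D$. Finally $\mu(D)=\int_Db^\natural\,d\mu=\int_Wb\,dm<\infty$.
\end{proof}

\end{document}
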